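\documentclass[a4paper, reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Zb}{\breve{\mathbb{Z}}_p}
\newcommand{\Qb}{\breve{\mathbb{Q}}_p}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
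\newcommand{\fo}{\mathfrak{o}}
\newcommand{\tG}{\tilde G}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}

\begin{document}

\title{Intersection numbers on RZ-spaces as traces of Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The Arithmetic Fundamental Lemma (AFL) of W.~Zhang \cite{Z1} and the conjecture of Kudla and Rapoport \cite{KR} compute intersection numbers of special cycles on Rapoport--Zink spaces (RZ-spaces). The first cases of the AFL were obtained by studying the intersection as a scheme, see \cite{Z1,RTZ,M1}. Both statements are now theorems \cite{Z2,MZ,ZZ,LZ1,LZ2}. Their proofs are inductions that depend on special divisors and on knowing the answer in advance.

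Over function fields there is a direct method, due to Yun \cite{Yun} and developed in \cite{YZ,FYZ,FK,Wa}. Its first step writes the intersection number as the trace of Frobenius, composed with a Hecke operator, on the cohomology of a Hitchin fiber. Orbital integrals are traces of Frobenius on the same cohomology, so the two sides of an AFL become objects of the same kind.

In this paper we prove such a trace formula in mixed characteristic. It holds for all primes $p$ and all unramified groups of Hodge type, and the intersection may have any dimension. The Hitchin fiber is replaced by an affine Springer fiber in the Witt vector affine Grassmannian \cite{Zhu,BS1}. This is only a perfect scheme, while the intersection is a non-reduced scheme on which $p$ need not vanish. Moreover, there is no smooth Hitchin space in which the two could be compared. Our main task is to construct a substitute for that space.

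We use the contraction principle of Fujiwara \cite{Fu} and Varshavsky \cite{Va}, the tilting of \'etale cohomology \cite{CS}, and the theory of displays \cite{Zi,Lau,BP}. Our Hecke operator is a Witt vector analogue of the monopole operators of \cite{BFN,HKW}. Virtual classes of special cycles have been constructed in great generality by Madapusi \cite{Ma}. For CM cycles on Lubin--Tate space, Q.~Li \cite{Li} has proved an intersection formula of a different kind.

\subsection*{Part I: Special cycles and affine Springer fibers}

Let $\F$ be an algebraic closure of $\F_p$, let $\Zb=W(\F)$, $\Qb=\Zb[1/p]$, and let $\sigma$ be the Frobenius on Witt vectors. We fix the following data.
\begin{itemize}
\item[(i)] A reductive group $\tG\subset GL(\Lambda)$ over $\Zp$, and a central torus $D\subset\tG$ that contains the scalars and whose character group has a Galois stable basis. We put $G=\tG/D$.
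\item[(ii)] A cocharacter $\mu$ of $\tG_{\Zb}$ with weights $0$ and $1$ on $\Lambda$, and $b\in\tG(\Zb)\sigma(\mu(p))^{-1}$. We assume that the $p$-divisible group $\mathbb X$ with covariant Dieudonn\'e module $(\Lambda\otimes\Zb,\,pb\sigma)$ is formal.
\item[(iii)] A closed $G$-stable subscheme $Y$ of $E=\End_D(\Lambda)^m$ that is smooth over $\Zp$.
\end{itemize}
Let $\Fl$ be the flag variety of $\mu$ and let $d$ be its dimension. Let $\cN$ be the RZ-space of $(\tG,\mu,b)$, divided by $D(\Qp)/D(\Zp)$. It is regular of dimension $d+1$. Let $E^+$ be the part of $E_{\Zb}$ where $\mu$ has weights $\le0$, that is, the part that preserves the Hodge filtration. Then $Y^+=Y\cap E^+$ is the attractor of a $\mathbb G_m$-action on $Y$, hence smooth. We assume throughout that
\begin{equation}\label{eqDim}
Y^+\text{ has pure codimension }d+1\text{ in }Y.
\end{equation}

\begin{defn}
An element $v\in Y(\Qb)$ with $b\sigma(v)=v$ is \emph{regular semi-simple} if its $G$-orbit is closed and its stabilizer in $G$ is trivial. Such a $v$ is a tuple of quasi-endomorphisms of $\mathbb X$. The \emph{special cycle} $\cZ(v)\subset\cN$ is the locus where all of them are endomorphisms, see \cite[Proposition 2.9]{RZ}.
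\end{defn}

We will see that $\cZ(v)$ is a proper scheme. Its expected dimension is $0$ by \eqref{eqDim}, and its virtual length is the \emph{intersection number} $\Int(v)\in\mathbb Z$, see Definition \ref{defInt}.

\begin{ex}\label{exIntro}
(1) Let $G=U(V)$ be unramified of rank $r$, let $\mu$ have signature $(1,r-1)$, and let $Y=V^r$. Then $\Int(v)$ is the intersection number of $r$ Kudla--Rapoport divisors. The choice $Y=\mathfrak u(V)\times V$ leads to the intersections $\cZ(x)\cap\cZ(j)$ of \cite{M1}, without the assumption that they are artinian.

(2) Let $H_1,H_2\subset G'\subset GL(\Lambda')$ define embeddings of RZ-spaces $\cN_1,\cN_2\subset\cN'$ with $\dim\cN_1+\dim\cN_2=\dim\cN'$. Take $\tG=H_1\times H_2$, acting on $\Lambda'\oplus\Lambda'$, with $D$ embedded diagonally. Take $Y=G'$, embedded by $g\mapsto\left(\begin{smallmatrix}0&g^{-1}\\ g&0\end{smallmatrix}\right)$. Then
$$\Int(g)=\chi\big(\cN',\cO_{g\cN_1}\otimes^{\mathbb L}\cO_{\cN_2}\big).$$
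This covers the diagonal cycles of the AFL and their orthogonal analogues. It also covers pairs such as $G(Sp_4\times Sp_2)\subset G(Sp_6\times Sp_4)$.
\end{ex}

The \emph{affine Springer fiber} of $v$ is the perfectly projective scheme
$$X=\{g\in\Gr_G\mid g^{-1}v\text{ is integral}\},$$
with its Frobenius endomorphism $F:g\mapsto b\sigma(g)$. Let $h_1,h_2:C\to X$ be the space of pairs of points of $X$ in relative position $\mu$. Via $h_1$, it is closed in an $\Fl$-bundle $P\to X$. Over the Witt vectors of $P$, the condition $v\in Y^+$ consists of $d+1$ equations which force $p$ to be nilpotent. The residue along $p=0$ of their Euler class is an element $\varepsilon\in H^{2d}_C(P,\Ql)$, see Definition \ref{defT}. Here $\ell\neq p$. We obtain a degree preserving operator
$$T:H^*(X,\Ql)\longrightarrow H^*(X,\Ql),\qquad \alpha\longmapsto h_{1*}(\varepsilon\cup h_2^*\alpha).$$

\subsection*{Part II: The trace formula}

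\begin{thm}\label{thmMain}
For every regular semi-simple $v$,
$$\Int(v)=\sum_i(-1)^i\Tr\big(T\circ F^*\mid H^i(X,\Ql)\big).$$
\end{thm}

The right hand side involves neither $p$-divisible groups nor their deformations. The theorem has two consequences that hold for all the above data.

For $k\ge1$, we can apply Weil restriction from $\mathbb Z_{p^k}$ to $(\tG,D,\Lambda,Y)$, with $\mu$ placed at one embedding. This gives the relative RZ-space over $\mathbb Q_{p^k}$, compare \cite{M1}. There is an integer $k_0\ge1$ such that, for $k\equiv1\bmod k_0$, the orbit of $v$ defines a regular semi-simple element $v_k$ for the new data, see Section \ref{sectCons}.

\begin{cor}\label{corBC}
There are finitely many Weil $p^{k_0}$-numbers $\alpha_i$ of absolute value at most $p^{k_0\dim X}$, and constants $\lambda_i$, such that
$$\Int(v_{1+jk_0})=\sum_i\lambda_i\alpha_i^{\,j}\qquad\text{for all }j\ge0.$$
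In particular, $\Int(v_k)=O(p^{k\dim X})$, and $\Int(v)$ is determined by the $\Int(v_k)$ for large $k$.
\end{cor}

Thus an identity between $\Int(v_k)$ and a fixed linear combination of point counts over $\F_{p^k}$ holds for all these $k$ once it holds for large $k$.

\begin{cor}\label{corLC}
The function $\Int$ is locally constant on the set of regular semi-simple elements.
\end{cor}

For the AFL, Corollary \ref{corLC} is due to Mihatsch \cite{M2}.

We note what is not proved here. We do not identify the trace with the derivative of an orbital integral on a second group. Ramified groups, non-hyperspecial levels and non-trivial stabilizers are not treated.

The proof runs as follows. We embed $X$ into a smooth variety $U$ over $\F$, obtained by truncating Witt vectors. We extend $F\circ h_2$ to an approximate Hecke correspondence on $U$, whose modification takes place along a moving divisor $p=[\pi]$. This correspondence contracts towards $X$, so its virtual number of fixed points is the trace (Section \ref{sectCorr}). On the other hand, the fixed point equations alone define an approximate shtuka, and thereby a map from a perfectoid ring to $\cN$. We show that the remaining equations agree to first order with those of $\cZ(v)$, and that the map has degree one (Sections \ref{sectApprox} and \ref{sectProof}). Our conventions on norms, lifting and cohomology are collected in the appendix.

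\part{Special cycles and affine Springer fibers}

\section{The cycles $\cZ(v)$}

\subsection{RZ-spaces and displays}\label{ssRZ}

For a $G$-torsor $\cP$ we write $Y_\cP$, $E_\cP$, $\Fl_\cP$ for the twisted forms. A \emph{flag} is a section of $\Fl_\cP$. It determines forms of $Y^+$ and $E^+$, which we denote by the same letters. Let $u:\mathbb A^d\to\tG_{\Zb}$ parametrize the unipotent subgroup of $\mu$-weight $1$.

We use the following facts from \cite{BP}. (The cocharacter there is $t\mapsto t\mu(t)^{-1}$.) The RZ-space of $(\tG,\mu,b)$ is a closed formal subscheme of the RZ-space of $\mathbb X$. It is formally smooth over $\Zb$ of relative dimension $d$, and it carries a universal $\tG$-display. Lifting a point along a square zero ideal is the same as lifting its display, since both amount to lifting the Hodge flag \cite[\S3.5]{BP}. Locally, a display over $R$ is given by an element $\gamma\in\tG(W(R))$. If $R=\F$, then $u([y])^{-1}\gamma$ over $\F[[y_1,\dots,y_d]]$ is the universal deformation in characteristic $p$ \cite[3.5.9]{BP}.

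By \cite{Zi,Lau}, the $m$-tuples of $D$-linear endomorphisms of the associated $p$-divisible group are the elements $w=(w_{-1},w_0,w_1)\in E\otimes W(R)$, decomposed by weights, such that $w_1$ vanishes in $R$ and $\phi(w)=w$. Here
\begin{equation}\label{eqPhi}
\phi(w)=\gamma\cdot(p\sigma(w_{-1}),\,\sigma(w_0),\,\sigma_1(w_1)),
\end{equation}
where $\sigma_1$ is the inverse of the Verschiebung.

Let $R'\to R$ be a surjection whose kernel $\fa$ has square zero, and let the display be lifted to $R'$. Extend $\sigma_1$ by zero on $[\fa]\subset W(R')$. Then $\phi$ is defined on all lifts of $w$ to $W(R')$, and it kills $E\otimes[\fa]$. For any such lift, the sequence of its $\phi$-iterates becomes constant. The limit $\tilde w$ is the unique $\phi$-invariant lift, called the \emph{crystalline realization} of $w$. Its image in $(E/E^+)\otimes\fa$ is the obstruction to lifting $w$. See \cite[Theorems 44 and 46]{Zi} and \cite[\S3.5]{BP}.

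The group $D(\Qp)/D(\Zp)$ acts freely on the set of connected components of the RZ-space, so we may identify $\cN$ with a union of components. By \cite[Proposition 3.11]{Zhu}, the perfection of $\cN_{\rm red}$ is
\begin{equation}\label{eqADLV}
\{g\in\Gr_G\mid g^{-1}b\sigma(g)\in G(\Zb)\sigma(\mu(p))^{-1}G(\Zb)\}.
\end{equation}
To pass from $\tG$ to $G$ here, one uses that $X_*(D)_\sigma$ is torsion free and hence injects into $\pi_1(\tG)_\sigma$.

\subsection{Regular semi-simple elements}

From now on $v$ is regular semi-simple. The Newton cocharacter of $b$ fixes $v$, so it takes values in $D$. In particular, the isocrystal $\End_D(\Lambda)\otimes\Qb$ has slope zero. We fix an embedding of $G$ into some $GL_h$.

\begin{lem}\label{lemInv}
There are a finite tuple $c$ of $G$-invariant polynomials on $E$ with coefficients in $\Zp$, and an integer $l\ge1$, with the following properties.
\begin{itemize}
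\item[(1)] The subscheme $O=\{c=0\}\subset Y_{\Qp}$ is a $G$-torsor that contains $v$.
\item[(2)] On $Y^+$, the ideal generated by $c$ contains $p^l$.
\item[(3)] There are equivariant polynomial maps $\psi_j:E\to E^\vee$ and $\psi'_j:E\to E$ over $\Zp$ such that $\sum_j\langle\psi_j(w),x\rangle\psi_j'(w)\equiv p^lx\bmod c(w)$ for $w\in Y$ and $x\in E$.
\item[(4)] Let $R$ be perfect, let $w_1,w_2\in Y(W(R))$ be zeros of $c$, and let $g\in G(W(R)[1/p])$ be defined by $gw_1=w_2$. Then the entries of $p^{l-1}(g-1)$ lie in the ideal generated by the entries of $w_1-w_2$.
\item[(5)] Let $R$ be perfect, let $\cP$ be a $G$-torsor on $W(R)$, and let $w\in Y_\cP(W(R))$ satisfy $c(w)\equiv0\bmod p^j$ with $j>2l$. Then there is $w^\natural\in Y_\cP(W(R))$ with
$$c(w^\natural)=0,\qquad w^\natural\equiv w\bmod p^{j-l},\qquad\|w^\natural-w\|\le\|c(w)\|.$$
Its formation commutes with base change, with $\sigma$, and with isomorphisms of torsors over $W(R)[1/p]$.
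\end{itemize}
\end{lem}

\begin{proof}
The image of $v$ in $Y_{\Qp}/\!/G$ is fixed by $\sigma$, hence rational. By Luna's slice theorem, the quotient map is a $G$-torsor near that point. Take for $c$ integral generators of its ideal. This gives (1). The other assertions hold for all large $l$.

For (2), we need $O\cap Y^+=\emptyset$. A point of this intersection would have a limit under $\mu$. The limit lies in the closed orbit $O$ and is fixed by $\mu$, which is non-trivial in $G$ by \eqref{eqDim}. This is impossible.

For (3), note that the equivariant maps $O\to E$ form a $\Qp$-form of $E$. Take a basis and the dual basis, extend them equivariantly to $E$, and clear denominators. Part (4) holds because the division map $O\times O\to G$ is polynomial and equals $1$ on the diagonal.

For (5), let $\fo\subset\Zp[E]$ be the ideal of polynomials that vanish on $O$. Since $O$ is smooth and $G_{\Qp}$ is linearly reductive, the first order neighborhood of $O$ in $E_{\Qp}$ retracts equivariantly onto $O$. Extend the retraction to an equivariant polynomial map $r:E_{\Qp}\to E_{\Qp}$. For some $e$, the entries of $r-\mathrm{id}$ lie in $p^{-e}\fo$, we have $r^*\fo\subset p^{-e}\fo^2$, and $\fo\subset p^{-e}(c)$ on $Y$. If $l\ge2e$, then the iterates $r^i(w)$ converge $p$-adically, and their limit $w^\natural$ has the stated properties. For the inequality, recall that $\|px\|=\|x\|$.
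\end{proof}

We fix $c$ and $l$, and we put $n=4l$.

\subsection{Intersection numbers}

Let $\cI$ be the ideal sheaf of $\cZ(v)$.

\begin{lem}\label{lemInY}
On $V(\cI^2)$, the crystalline realization of $v$ lies in $Y$.
\end{lem}

\begin{proof}
We check this on Artinian local rings, by induction on the length. Over $\F$ it is clear. For the inductive step we use the notation of Section \ref{ssRZ}. As $Y$ is smooth, we may start the iteration from a lift $w\in Y(W(R'))$. So it suffices to show that $\phi(w)$ lies in $Y$ again.

Give degree $j$ to the coordinates of $w_j$. After inverting a polynomial of degree $0$ that is a unit at $w$, the ideal of $Y$ is generated by homogeneous polynomials whose differentials are non-zero at the $\F$-point $(0,w_0,0)$. Such a polynomial $q$ has degree $-1$, $0$ or $1$. The value of $\sigma(q)$ at $(p\sigma w_{-1},\sigma w_0,\sigma_1w_1)$ is then $p\sigma(q(w))$, $\sigma(q(w))$ or $\sigma_1(q(w))$, respectively. This is checked on monomials, using $\sigma=p\sigma_1$. Hence these values vanish, and the inverted polynomial remains a unit.
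\end{proof}

Over $\cZ(v)$, the element $v$ therefore defines a section of $Y^+$. Let $\cE\subset E/E^+$ be the pullback of the normal bundle of $Y^+$ in $Y$. It has rank $d+1$. By Lemma \ref{lemInY}, the obstruction to lifting $v$ lies in $\cE\otimes\cI/\cI^2$. It defines a surjection $\cE^\vee\to\cI/\cI^2$, and thus an embedding of the normal cone $\mathfrak C$ of $\cZ(v)\subset\cN$ into the total space of $\cE$.

\begin{defn}\label{defInt}
We put $\cO^{\rm vir}=\cO_{\mathfrak C}\otimes^{\mathbb L}_{\cO_\cE}\cO_{\cZ(v)}$ and $\Int(v)=\chi(\cZ(v),\cO^{\rm vir})$, where $\chi$ is the alternating sum of the lengths of the cohomology groups.
\end{defn}

This is finite by Proposition \ref{propProper} below. In Example \ref{exIntro} for $Y=V^r$ and $Y=G'$, the cycle $\cZ(v)$ is the pullback of a regular immersion with normal bundle $\cE$. Deformation to the normal cone then shows that $\Int(v)$ is the usual Euler characteristic of a derived tensor product.

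The cone $\mathfrak C$ has dimension $d+1$. By homotopy invariance of Chow groups, its class in the Grothendieck group of $\cE$ is a combination of classes of fibers. So there are integers $n_z$, indexed by finitely many closed points $z$, such that
\begin{equation}\label{eqPoints}
[\cO^{\rm vir}]=\sum n_z[\cO_z],\qquad\Int(v)=\sum n_z.
\end{equation}

\section{The affine Springer fiber and the operator $T$}

Let $R$ be a perfect $\F$-algebra, $\pi\in R$, and $\xi=p-[\pi]$. This is not a zero divisor in $W(R)$. Let $\cP$ be a $G$-torsor on $W(R)$ with a flag modulo $\xi$. Its \emph{modification} $\cP'$ is the torsor that agrees with $\cP$ away from $\xi$ and has the local sections $g\mu(\xi)$, where $g$ is a local section of $\cP$ adapted to the flag. A section $w$ of $E_\cP$ is also a section of $E_{\cP'}$ if and only if its image
$$\bar w\in(E_\cP/\xi)/E^+$$
vanishes.

By Lemma \ref{lemInv} (1), $X(R)$ is the set of isomorphism classes of pairs $(\cP,w)$ with $w\in Y_\cP(W(R))$ and $c(w)=0$. We write $(\cP_X,w_X)$ for the universal pair. This description makes sense over $\F_p$, and $F(\cP,w)=(\sigma^*\cP,\sigma w)$ is the geometric Frobenius. Since $g^{\pm1}$ is a polynomial function of $g^{-1}v$, the closed subspace $X\subset\Gr_G$ is bounded. So it is perfectly projective by \cite{BS1}.

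Let $P\to X$ be the perfection of the bundle of flags of $\cP_X$ modulo $p$, and let $C\subset P$ be the locus $\bar w=0$ for $\pi=0$. The maps $h_1$ and $h_2$ send a point of $C$ to $(\cP,w)$ and $(\cP',w)$. We put
$$Z=\{h_1=F\circ h_2\}\subset C.$$

\begin{prop}\label{propProper}
The formal scheme $\cZ(v)$ is a proper scheme over some $\Zb/p^N$, and $Z$ is the perfection of its reduced subscheme.
\end{prop}

\begin{proof}
The second claim follows from \eqref{eqADLV}. For the first, it suffices to show that every map $\Spf\cO\to\cZ(v)$ factors through $\cN_{\rm red}$, where $\cO$ is a complete discrete valuation ring with residue field $\F$.

Over $\cO$, the element $v$ is given by some $w\in Y(W(\cO))$ with $\phi(w)=w$. Then $c(w)$ is fixed by $\sigma$ and vanishes in $W(\F)$, so it is zero. By Lemma \ref{lemInv} (2), $\cO\cong\F[[t]]$. At the generic point, $w$ is a Frobenius invariant point of $O$, so the Newton cocharacter lies in $D$ there as well. Hence each $D$-isotypic summand of the $p$-divisible group is isoclinic over $\Spec\cO$. By the isogeny theorem \cite[Theorem 2.17]{dJO}, it is isogenous to a constant group. Thus the framing is defined over $\Spec\cO$, as required.
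\end{proof}

Choose a torsor $\Spec R\to P$ under a vector bundle with affine total space (Jouanolou's trick), and perfect it. Let $C'$ be the preimage of $C$. Lift the tautological flag to $W(R)$. By Lemma \ref{lemInv} (2), the locus $w_X\in Y^+$ in $\Spec W(R)$ has underlying set $C'$. So the cycle class of $Y^+\subset Y$ pulls back to $H^{2d+2}_{C'}(W(R))$. Let $R_\pi$ be the $\pi$-adic completion of $R[\pi^{1/p^\infty}]$. Tilting \eqref{eqTilt} gives a residue map
\begin{equation}\label{eqRes}
H^{2d+2}_{C'}(W(R))\to H^{2d+2}_{C'}(R_\pi^\sharp)\cong H^{2d+2}_{C'\times0}(\mathbb A^1_R)\cong H^{2d}_{C'}(R)\cong H^{2d}_C(P).
\end{equation}

\begin{defn}\label{defT}
We let $\varepsilon\in H^{2d}_C(P)$ be the residue of $w_X^*\,\mathrm{cl}(Y^+)$, and $T(\alpha)=h_{1*}(\varepsilon\cup h_2^*\alpha)$. Here $h_{1*}$ is integration along the fibers of $P\to X$.
\end{defn}

The class $\varepsilon$ does not depend on the choices. Indeed, two Jouanolou torsors are dominated by a third, and two lifts of the flag are joined by a lift over $R[\tau^{1/p^\infty}]$.

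\section{Approximate endomorphisms}\label{sectApprox}

In this section, $S$ is a perfect $\F$-algebra that is complete with respect to a finitely generated ideal $J$. We put $\fn=\sqrt J$, fix $\pi\in\fn$, and write $\xi=p-[\pi]$ and $S^\sharp=W(S)/\xi$.

\subsection{Shtukas define points of $\cN$}

\begin{defn}
A \emph{shtuka} over $S$ consists of a $\tG$-torsor $\cP$ on $W(S)$, a flag modulo $\xi$, and an isomorphism $\gamma:\sigma^*\cP'\to\cP$. For $w\in E_\cP\cap E_{\cP'}$ we put $\phi(w)=\gamma(\sigma w)\in E_\cP$.
\end{defn}

The canonical map $W(S)\to W(S^\sharp)$ commutes with $\sigma$ and with Teichm\"uller representatives, and $\sigma_1$ of the image of $\xi$ is a unit $\eta$. So a shtuka gives a $\tG$-display over $S^\sharp$, locally the one attached to $\gamma\cdot\sigma(\mu)(\eta)^{-1}$. This base change carries $\phi$ to the operator \eqref{eqPhi}.

\begin{prop}\label{propFraming}
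Suppose that the reduction of a shtuka modulo $\fn$ is identified with the display of a point $f_0\in\cN(S/\fn)$. Then $f_0$ extends, functorially in $S$, to a map $f:\Spf S^\sharp\to\cN$ whose $p$-divisible group is that of the shtuka. At each test point, the two $\tG$-displays agree, and the shtuka with its framing is constant modulo $[\varpi]$ for some $\varpi\in\fm$.
\end{prop}

\begin{proof}
Let $x_1,\dots,x_r\in\fn$ include $\pi$ and generators of $J$. Let $A'$ be the $p$-adic completion of $W(S)/([x_1],\dots,[x_r])$, and let $\fn'\subset A'$ be the image of $W(\fn)$. In $A'$ we have $\xi=p$, and $\sigma^j(x)\to0$ for every $x\in\fn'$. Any given element of $W(\fn)$ maps into $p^N\fn'$ once the list of the $x_i$ is long enough.

Over $A'[1/p]$, the map $\gamma$ induces an isomorphism $\beta:\sigma^*\Lambda_\cP\to\Lambda_\cP$. Lift the framing of $f_0$ to a $D$-linear map $\rho:\Lambda_\cP[1/p]\to\Lambda\otimes W(S)[1/p]$, and lift its inverse likewise. Let $\mathfrak d$ be an order in the algebra of $b\sigma$-invariants of $\End_D(\Lambda)\otimes\Qb$. It spans this isocrystal. For a long enough list, $\rho$ is invertible over $A'[1/p]$ and
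$$\rho\beta\sigma(\rho)^{-1}=\kappa b,\qquad\kappa\in1+p\,\mathfrak d\otimes\fn'.$$
Let $\sigma_b=1\otimes\sigma$ on $\mathfrak d\otimes A'$. The product $\theta=\kappa\,\sigma_b(\kappa)\,\sigma_b^2(\kappa)\cdots$ converges, and $\theta^{-1}\rho$ carries $\beta$ to $b$. It is the only $D$-linear lift with this property, because $\sigma$ has no non-zero fixed vector in $\fn'[1/p]$. We obtain a quasi-isogeny of displays over $S/(x_1,\dots,x_r)$. This defines a functorial map $f$ from $\Spf S^\sharp$ to the RZ-space of $\mathbb X$.

Now let $S=\cO_K$ be a test point. Choose a section of its residue field, and take for $\rho$ the constant lift of the framing. Then $\kappa$ and $\theta$ lie in $\tG$. If $A'=W(\cO_K)/[\varpi]$ with $|\varpi|$ close to $1$, then $\theta$ is integral and congruent to $1$ modulo $p$. So the framed shtuka is constant modulo $[\varpi]$, and its display modulo $\varpi$ comes from a point of $\cN$. By the deformation theory of Section \ref{ssRZ}, so does its display over $\cO_K^\sharp$. This point equals $f$ by rigidity of quasi-isogenies. For general $S$, the local equations of $\cN$ thus vanish at all test points. Hence they vanish, see Section \ref{ssTest}.
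\end{proof}

\subsection{The equations of $\cZ(v)$}

We now assume that $f_0$ factors through $Z$. We fix a test point $S\to\cO_K$ and write $A=W(\cO_K)$. By abuse of notation, $\varpi$ also denotes the image of $[\varpi]$ in $\cO_K^\sharp$.

\begin{lem}\label{lemRigid}
Let $\varpi\in\fm$, possibly zero. Let $x,y\in E_\cP\cap E_{\cP'}$ be sections over $A$ that reduce to $v$ modulo $W(\fm)$, with $x\in Y_\cP$. If both are fixed by $\phi$ modulo $([\varpi],p^n)$, then $x\equiv y\bmod([\varpi],p^{n-l})$.
\end{lem}

\begin{proof}
Let $q$ be one of the elements $\langle\psi_j(x),x-y\rangle$, or an entry of $c(x)$. It is the value at $(x,y)$ of a $G$-invariant polynomial over $\Zp$. Hence $\sigma(q)\equiv q$ modulo $([\varpi],p^n)$. Since $q\in W(\fm)$, iteration gives $q\equiv0$. Lemma \ref{lemInv} (3) now shows $p^l(x-y)\equiv0$. We conclude because $A/[\varpi]$ has no $p$-torsion.
\end{proof}

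\begin{prop}\label{propApprox}
Let $w,w'\in Y_\cP(A)$ reduce to $v$ modulo $W(\fm)$, with $\bar w'=0$. Assume that
$$w\equiv\phi(w')\bmod p^n\qquad\text{and}\qquad\|w-w'\|\le\max(|\bar w|,|\pi|^l).$$
Then the following hold.
\begin{itemize}
\item[(1)] $|\pi|^l\le|\bar w|$ and $\|c(w)\|_n\le|\bar w|^p$.
\item[(2)] The entries of $\bar w$ generate the ideal $I=\cI\cdot\cO_K^\sharp$, and $\bar w$ modulo $I^2$ is the obstruction to lifting $v$ from $\cO_K^\sharp/I$ to $\cO_K^\sharp/I^2$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\delta=\|w-w'\|$. From $c(w)\equiv\sigma c(w')\bmod p^n$ we get $\|c(w)\|_n\le\max(\|c(w)\|_n,\delta)^p$. As $\|c(w)\|_n<1$, this means $\|c(w)\|_n\le\delta^p$. Lemma \ref{lemInv} (2) gives the inequality
\begin{equation}\label{eqStable}
|\pi|^l\le\max\big(\|c(w)\|_n,\ |\pi|^n,\ |\bar w|\big),
\end{equation}
which is valid for any section $w$ of $Y_\cP$. If $|\bar w|<|\pi|^l$, then all three terms on the right would be smaller than $|\pi|^l$. This proves (1). We prove (2) in two steps.

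\emph{First step: Exact solutions.} Let $0\ne\varpi\in\fm$. Call $v'\in E_\cP\cap E_{\cP'}$ a \emph{solution modulo $\varpi$} if $\phi(v')\equiv v'\bmod[\varpi]$ and if $v'$ induces $v$ on the display over $\cO_K^\sharp/\varpi$. In this case, put $\tilde v=\phi(v')$. The ideal $[\varpi]A$ maps to $[\fa]\subset W(\cO_K^\sharp/\varpi^2)$, where $\fa=(\varpi)$. So $\phi$ kills the image of $\tilde v-v'$ there. It follows that $\tilde v$ maps to the crystalline realization of $v$, and that $\bar{\tilde v}$ modulo $\varpi^2$ is the obstruction.

We claim that a solution exists whenever $|\varpi|\ge|I|$. For $|\varpi|$ close to $1$ this follows from Proposition \ref{propFraming}. Let $v'$ be a solution modulo $\varpi$, and let $|\varpi|\ge|\varpi_1|\ge\max(|\varpi|^2,|I|)$. The obstruction vanishes modulo $\varpi_1$. Hence $\tilde v-v'\equiv[\varpi]y\bmod[\varpi_1]$ for some $y$ with $\bar y=0$. Since $\phi([\varpi]y)=[\varpi^p]\phi(y)$, the element $v'+[\varpi]y$ is a solution modulo $\varpi_1$. The claim follows.

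\emph{Second step: Comparison.} Choose $\varpi$ with $|\varpi|=\max(|\bar w|,|I|)$. We may assume $\varpi\ne0$. Let $v'$ be a solution modulo $\varpi$. By (1), $w\equiv w'\bmod[\varpi]$, so Lemma \ref{lemRigid} applies to $w'$ and $v'$. Also by (1), $p^l\in(\xi,[\varpi])$. Therefore
$$w'-v'=p^{n-2l}\xi x+[\varpi]y$$
for some $x,y\in E_\cP$. Here $\bar y=0$, because $\varpi$ is not a zero divisor in $\cO_K^\sharp$. Applying $\phi$ gives $w\equiv\tilde v\bmod(p^{2l},[\varpi^p])$. So $\bar w\equiv\bar{\tilde v}$ modulo $\varpi^2$. The entries of $\bar{\tilde v}$ generate $I$ modulo $\varpi^2$. By the choice of $\varpi$, this forces $|\bar w|=|I|=|\varpi|$.
\end{proof}

\part{The trace formula}

\section{A contracting correspondence}\label{sectCorr}

\subsection{The ambient space}

The torsor $\cP_X$ modulo $p^n$ descends to $W_n(X_0)$ for some projective model $X_0$ of $X$. The scheme $W_n(X_0)$ embeds into a projective space over $\Zb$. On it, the rank $h$ vector bundle attached to $\cP_X$ is a quotient of some $\cO(-j)^N$. Let $\mathbb V$ be the $GL_h/G$-bundle over the Grassmannian of rank $h$ quotients of $\cO(-j)^N$ on that projective space. It is smooth and quasi-projective over $\Zb$, and it carries a $G$-torsor $\cQ$. We have a map $W_n(X)\to\mathbb V$ under which $\cQ$ pulls back to $\cP_X$.

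Define perfectly smooth, quasi-projective schemes $V$ and $U$ by
$$V(R)=\mathbb V(W_n(R)),\qquad U(R)=Y_\cQ(W_n(R)).$$
The above map and $w_X$ give closed immersions of $X$ into $V$ and $U$. Let $w$ be the tautological section modulo $p^n$. We have closed subschemes
$$U\ \supset\ U_1=\{c(w)\equiv0\bmod p^n\}\ \supset\ U_2=U_1\times_VX\ \supset\ X.$$
The function $\|c(w)\|_n$ is the absolute value of a finitely generated ideal that defines $U_1$ in $U$. Likewise, $\|w-w_X\|_n$ is the absolute value of a finitely generated ideal sheaf that defines $X$ in $U_2$. To see this, embed $E_{\cP_X}$ over $W_n(X)$ as a subbundle of a sum of Teichm\"uller line bundles, and take the Teichm\"uller coefficients of the components of $w-w_X$.

\subsection{The correspondence}

Let $P_U\to U$ be the perfected bundle of flags modulo $p$. Let $Q_0\to P_U$ be a perfected Jouanolou torsor, of relative dimension $a$, and let $Q=Q_0\times\Spec\F[\pi^{1/p^\infty}]$. Write $\pr:Q\to U$ for the projection. Let $Z'\subset C'\subset Q_0\times\{0\}$ be the preimages of $Z\subset C\subset P_U$. Let $(R,\fn)$ be the henselization of $Q$ along $C'$.

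Lift $\cQ$ to a torsor $\cP$ on $W(Q_0)$ that equals $\cP_X$ over $Q_0\times_VX$, and lift the flag to $W(Q_0)$. Let $\cP'$ be the modification of $\cP$ along $\xi=p-[\pi]$.

We will use \emph{charts}. Let $w_0$ be a section of $Y_\cP$ over $W(R)$, or over the Witt vectors of a perfect quotient of $R$. A linear projection of $E_\cP$ onto the tangent module $T_{w_0}Y$ is \'etale on $Y_\cP$ along $w_0$. So it identifies the sections congruent to $w_0$ modulo $(p,W(\fn))$ with the tangent vectors that vanish modulo this ideal. It preserves the ideal generated by the difference of two sections. In particular, it is an isometry for $\|\cdot\|$ and $\|\cdot\|_n$.

\emph{First step: The section $w$.} We lift the tautological section from $W_n(R)$ to $W(R)$ in such a way that
\begin{equation}\label{eqLift}
\|w-w_X\|=\|w-w_X\|_n\qquad\text{on }\Spec R\times_VX.
\end{equation}
To do so, work first on this closed subscheme, in a chart at $w_X$. Write the tangent module as a summand of a free module, extend the Teichm\"uller expansions of the coordinates of $w$ by zero, and project back. Then extend to $W(R)$ by smoothness.

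\emph{Second step: The section $w'$.} Choose a section $w_0$ of $Y^+$ over $W(R)$ that is congruent to $w$ modulo $(p,W(\fn))$. Write $T_{w_0}Y=T_{w_0}Y^+\oplus M$, and choose a chart whose projection maps $E^+$ onto $T_{w_0}Y^+$. In this chart $Y^+$ is the first summand. Let $w=(w^+,x)$, and let $s^\sharp\in M/\xi$ be the image of $x$. Then $s^\sharp$ is the projection of $\bar w$, and $|s^\sharp|=|\bar w|$.

By Lemma \ref{lemDiv}, there is $s\in M$ with $s\equiv x\bmod\xi$ and $\|s\|\le\max(|\bar w|,|\pi|^l)$. Put $w'=(w^+,x-s)$. Then
\begin{equation}\label{eqwprime}
\bar w'=0,\qquad\|w-w'\|=\|s\|\le\max(|\bar w|,|\pi|^l).
\end{equation}
Let $s^\flat\in M/p$ be the image of $s$, and let $\Sigma\subset\Spec R$ be its zero locus. The Teichm\"uller expansion of $s$ shows $|\bar w|\le\max(|s^\flat|,|\pi|\,\|s\|)$. This has two consequences. First,
\begin{equation}\label{eqNorms}
|\pi|^l\le|\bar w|\quad\Longrightarrow\quad|s^\flat|=\|s\|=|\bar w|.
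\end{equation}
Second, on $\Sigma$ we have $\|s\|\le|\pi|^l$ and $|\bar w|\le|\pi|^{l+1}$. Together with \eqref{eqStable}, this gives
\begin{equation}\label{eqSigma}
\|w-w'\|\le|\pi|^l\le\|c(w)\|_n\qquad\text{on }\Sigma.
\end{equation}
In particular, $\pi=0$ and $w'=w$ on $\Sigma_1=\Sigma\cap\pr^{-1}(U_1)$. It follows that $\Sigma\cap\pr^{-1}(X)=C'$.

\emph{Third step: The map $\Phi$.} The pair $(\sigma^*\cP',\sigma w^\natural)$ defines a morphism $\Sigma_1\to X\subset V$. So we obtain a map $\nu:W_n(\Sigma_1)\to\mathbb V$ together with an isomorphism $\nu^*\cQ\cong\sigma^*\cP'$. Such pairs are the sections of a smooth quasi-projective scheme over $W_n(R)$. Hence we can extend this pair to $W_n(R)$. We define
$$\Phi=(\nu,\sigma w'):\Spec R\longrightarrow U.$$
On $C'$, the maps $\pr$ and $\Phi$ are induced by $h_1$ and $F\circ h_2$.

\subsection{Its fixed points}

The map $\Phi$, the bundle $M/p$ and the section $s^\flat$ descend to an \'etale neighborhood of $C'$ in $Q$. Let $N\subset\Spec R$ be the locus $\pr=\Phi$. Let $\Delta\in H^{2\dim U}_N(R)$ be the pullback of the class of the diagonal of $U$. We write $\deg$ for the composition $H^{BM}_{2a}(Z')\cong H_0(Z)\to\Ql$.

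\begin{prop}\label{propLef}
We have $N\cap\Sigma=Z'$, and
$$\deg\big(e(s^\flat)\cup\Delta\big)=\sum_i(-1)^i\Tr\big(T\circ F^*\mid H^i(X)\big).$$
\end{prop}

\begin{proof}
We use the properties (T1)--(T4) of Section \ref{ssLocal}. By (T3), $e(s^\flat)\cup\Delta$ is the trace of $e(s^\flat)$, viewed as a cohomological correspondence on $U$ supported on $\Sigma$. We apply (T4) three times.

\emph{From $U$ to $U_1$.} We have $\Phi^*c(w)=\sigma c(w')$ modulo $p^n$. By \eqref{eqSigma}, $\|\sigma c(w')\|_n\le\|c(w)\|_n^p$ on $\Sigma$.

\emph{From $U_1$ to $U_2$.} By construction, $\Phi$ maps $\Sigma_1$ into $U_2$.

\emph{From $U_2$ to $X$.} On $\Sigma\cap\pr^{-1}(U_2)$, the pullback under $\Phi$ of $\|w-w_X\|_n$ is at most $\|\sigma w-\sigma w^\natural\|$. Note that the norm $\|\cdot\|$ is the same for $\cP$ and $\cP'$ because $\pi=0$. By Lemma \ref{lemInv} (5) and \eqref{eqLift},
$$\|\sigma w-\sigma w^\natural\|\le\|c(w)\|^p=\|c(w)-c(w_X)\|^p\le\|w-w_X\|^p=\|w-w_X\|_n^p.$$

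Thus all fixed points lie over $X$, so they form $Z'$, and we may restrict $e(s^\flat)$ to $\pr^{-1}(X)$. There $w=w_X$ and $c(w)=0$. So $|\pi|^l\le|\bar w|$ by \eqref{eqStable}, and $\bar w$ vanishes only on $C'$. By \eqref{eqNorms} and Lemma \ref{lemEuler} (1), the class $e(s^\flat)$ is the tilt of $e(s^\sharp)=w_X^*\,\mathrm{cl}(Y^+)$. By Definition \ref{defT}, the restricted correspondence is therefore the pullback of $\varepsilon$ along the Jouanolou torsor. We conclude by (T2) and (T1).
\end{proof}

\section{Proof of Theorem \ref{thmMain}}\label{sectProof}

\subsection{Comparison of the Euler classes}

Let $S$ be the completion of the perfect ring of $N$ along $Z'$. Over $W_n(S)$, both $\cP$ and $\sigma^*\cP'$ are the pullback of $\cQ$ under the same map. So we have an isomorphism $\gamma:\sigma^*\cP'\to\cP$ modulo $p^n$, and it takes $\sigma w'$ to $w$. Over $Z'$ it is the truncation of the display that comes from $Z\to\cN$. Lift $\gamma$ to $W(S)$ compatibly with that display, and lift the resulting object from $G$ to $\tG$. We obtain a shtuka over $S$ and, by Proposition \ref{propFraming}, a map $f:\Spf S^\sharp\to\cN$. By \eqref{eqwprime}, Proposition \ref{propApprox} applies to $w$ and $w'$ at every test point of $S$.

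The map $Z'\to Z$ is the perfection of an affine bundle over $\cZ(v)_{\rm red}$ with affine total space. This bundle extends to a smooth affine formal scheme $\Spf B$ over the completion of $\cN$ along $Z$. The ring $B$ is regular, and $f$ lifts to a map $B\to S^\sharp$ that extends the given map on $Z'$. Consider the linear form
$$\Theta:H^{2d+2}_{Z'}(B)\to H^{2d+2}_{Z'}(S^\sharp)\cong H^{2d+2}_{Z'}(N)\xrightarrow{\ \cup\Delta\ }H^{BM}_{2a}(Z')\xrightarrow{\ \deg\ }\Ql.$$
Lift $\cE$ to a direct summand $\cE_B$ of the bundle $E/E^+$ on $B$. Lift the obstruction to an element $s_v\in\cI\cE_B$. Its entries generate $\cI B$.

\begin{prop}\label{propTheta}
We have $\Theta(e(s_v))=\deg(e(s^\flat)\cup\Delta)$.
\end{prop}

\begin{proof}
The projection $E/E^+\to M/\xi$ restricts to an isomorphism on $\cE_B\otimes_BS^\sharp$, since it does so over $Z'$. Consider an analytic test point of $S$. By Proposition \ref{propApprox} (1) and \eqref{eqNorms}, we have $|s^\flat|=\|s\|=|\bar w|$. This number is non-zero, because $N\cap\Sigma=Z'$. By Proposition \ref{propApprox} (2),
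$$|s_v-\bar w|\le|\bar w|^2<|\bar w|=|s^\sharp|.$$
So $e(s_v)$ pulls back to $e(s^\sharp)$ by Lemma \ref{lemEuler} (2), and $e(s^\sharp)$ tilts to $e(s^\flat)$ by Lemma \ref{lemEuler} (1).
\end{proof}

For $z\in Z(\F)$, let $[z]\in H^{2d+2}_{Z'}(B)$ be the cycle class of the fiber over $z$. By deformation to the normal cone, the Koszul complex of $s_v$ represents the pullback of $\cO^{\rm vir}$ in the $K$-group of $B$ with supports in $Z'$. We apply to \eqref{eqPoints} the Chern character with supports \cite{Gi} in degree $d+1$. It sends the Koszul complex of a section of a rank $d+1$ bundle to the Euler class of that section. Hence
\begin{equation}\label{eqEulerPoints}
e(s_v)=\sum n_z[z].
\end{equation}

\subsection{The local degree}

\begin{prop}\label{propDegree}
For every $z\in Z(\F)$, we have $\Theta([z])=1$.
\end{prop}

\begin{proof}
\emph{First step: A system of equations.} Write $\hat\cO_{\cN,z}=\Zb[[t_1,\dots,t_d]]$, so that $[z]=e(p,t)$. By Lemma \ref{lemEuler} (1), its tilt is $e(\pi,t^\flat)$, where $t^\flat$ is any lift of the reduction of $f^*t$ modulo $p$. The product with $\Delta$ is a multiple of the fundamental class of the fiber of $Z'$ over $z$, and the multiple is $\Theta([z])$. We compute it by setting $\pi=0$ and restricting to a local section of $Q_0\to P_U$. So we work over the completed perfect local ring $\hat R$ of $P_U$ at $z$.

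Let $x$ be local coordinates on $V$ centered at the image of $z$. Trivialize $\cQ$ near the corresponding point of $\mathbb V$. This trivializes $\cP$ and $\sigma^*\cP'$ modulo $p^n$. Lift the trivialization of $\cP$ to $W(\hat R)$ in such a way that $w_X$ is a constant $v_0$ on the locus $x=0$. We may assume that the flag modulo $p$ is the translate of the standard flag by $u(y)$. Then $x$, $y$ and $w\bmod p^n$ are coordinates on $\hat R$. For the last of these we use the Teichm\"uller coefficients in a chart at $v_0$.

The two trivializations extend $\gamma$ modulo $p^n$ from $N$ to $\hat R$. Lift it compatibly to a shtuka over $\hat R$. In coordinates, this is an element $\gamma\in\tG(W(\hat R))$, and
$$\phi(w')=\beta\sigma(w'),\qquad\beta=\gamma\cdot\sigma\big(u([y])\mu(p)\big)^{-1}.$$
Let $\gamma_0$ and $\beta_0$ be the values at the closed point. Write $x'$ for the $V$-component of $\Phi$.

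Adjoin a variable $\tau$ and complete. Choose formal coordinates on $\tG$ centered at $\gamma_0$ that extend formal coordinates on $G$. Let $\gamma_\tau$ be obtained from $\gamma$ by multiplying its coordinates by $[\tau]$. It defines an element $\beta_\tau$ and a shtuka. By Proposition \ref{propFraming}, it also defines a pullback $t_\tau$ of $t$. Consider the equations
\begin{equation}\label{eqSystem}
t_\tau=0,\qquad x=\tau x',\qquad w\equiv\beta_\tau\sigma(w')\bmod p^n.
\end{equation}
For $\tau=1$, their Euler class is $\Theta([z])$ times the class of the closed point.

\emph{Second step: For every $\tau$, the closed point is the only solution.} Consider a test point that satisfies \eqref{eqSystem}, and put $A=W(\cO_K)$. Since $t_\tau=0$, the shtuka is constant. So $\beta_\tau=g\beta_0\sigma(g)^{-1}$, for some $g\in\tG(A)$ that reduces to $1$ modulo $W(\fm)$ and takes the standard flag to $y$. The ideal $I$ of Proposition \ref{propApprox} is zero. That proposition gives $\bar w=0$ and $c(w)\equiv0\bmod p^n$. Hence $s=0$ and $w'=w$, and the test point lies in $\Sigma_1$.

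By Lemma \ref{lemRigid} with $\varpi=0$, we have $w\equiv gv_0\bmod p^{n-l}$. By Lemma \ref{lemInv} (5) and (4), $w^\natural=g_1v_0$ for some $g_1\in G(A)$ with $g_1\equiv g\bmod p$. Thus $(\cP,w^\natural)$ with its flag is the constant point $z$ of $C$. By the definition of $\Phi$ on $\Sigma_1$, we get $x'=0$ and
\begin{equation}\label{eqGamma}
\gamma\equiv\gamma_0\cdot\sigma\big(\mu(p)^{-1}g_1^{-1}u([y])\mu(p)\big)\bmod p^n\qquad\text{in }G.
\end{equation}
Indeed, the right hand side is the matrix of the unique isomorphism $\sigma^*\cP'\to G$ that takes $\sigma w^\natural$ to $v_0$.

It follows that $x=0$. Put $\delta=\|w-v_0\|_n<1$. By \eqref{eqLift}, $\|w-v_0\|=\delta$. Lemma \ref{lemInv} (5) and (4) then give $\|w^\natural-v_0\|\le\delta$ and $\|g_1-1\|\le\delta$. In particular $|y|\le\delta$. By \eqref{eqGamma}, we have $\|\gamma-\gamma_0\|_n\le\delta^p$ in $G$, and the same bound holds for $\gamma_\tau$. Now compare
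$$w\equiv\gamma_\tau\,\sigma\big(\mu(p)^{-1}u([y])^{-1}w\big)\bmod p^n\qquad\text{with}\qquad v_0=\gamma_0\,\sigma\big(\mu(p)^{-1}v_0\big).$$
We obtain $\delta\le\delta^p$. So $\delta=0$ and $y=0$, as claimed.

\emph{Third step: The case $\tau=0$.} By the second step and homotopy invariance, we may put $\tau=0$. The display is then $u([y])^{-1}\gamma_0$, which is the universal deformation. So $t_0$ is a regular system of parameters of $\F[[y]]$. Hence the first two groups of equations have the Euler class of $y=0$, $x=0$. On this locus $\bar v_0=0$, so $|\bar w|\le\|w-v_0\|$. By \eqref{eqwprime} and \eqref{eqLift},
$$\|\beta_0\sigma(w')-v_0\|_n\le\|w'-v_0\|^p\le\|w-v_0\|_n^p.$$
By Lemma \ref{lemEuler} (2), the third group of equations has the Euler class of $w\equiv v_0\bmod p^n$. Altogether we get the class of the closed point.
\end{proof}

\emph{End of the proof of Theorem \ref{thmMain}.} By \eqref{eqPoints}, \eqref{eqEulerPoints} and Proposition \ref{propDegree}, we have $\Int(v)=\Theta(e(s_v))$. By Propositions \ref{propTheta} and \ref{propLef}, this is the alternating trace of $T\circ F^*$.\qed

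\section{Consequences}\label{sectCons}

\begin{proof}[Proof of Corollary \ref{corBC}]
The class of the torsor $O$ is the $\sigma$-conjugacy class of $b$ in $G$. Its Kottwitz invariant in $\pi_1(G)_\sigma$ is torsion. Choose $k_0$ that kills this invariant and such that $\tG$ splits over $\mathbb Z_{p^{k_0}}$. Let $k\equiv1\bmod k_0$, and let $b_k$ be a basic element for the Weil restricted data. Its slopes are those of $b$ divided by $k$, so its $p$-divisible group is formal. Base change to $\mathbb Q_{p^k}$ multiplies the Kottwitz invariant of $O$ by $k$, and so does not change it. Hence the class of the Weil restriction of $O_{\mathbb Q_{p^k}}$ is that of $b_k$. In other words, this torsor has a point $v_k$ that is fixed by $b_k\sigma$.

The affine Springer fiber of $v_k$ is $X^k$, with Frobenius $(x_1,\dots,x_k)\mapsto(Fx_k,Fx_1,\dots,Fx_{k-1})$. Its Hecke operator is $T\otimes1\otimes\dots\otimes1$. Theorem \ref{thmMain} and the K\"unneth formula give
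$$\Int(v_k)=\sum_i(-1)^i\Tr\big(T\circ(F^*)^k\mid H^i(X)\big).$$
The conjugacy class of $\mu$ is defined over $\mathbb Z_{p^{k_0}}$, so $T$ commutes with $(F^*)^{k_0}$. Now decompose into generalized eigenspaces of $(F^*)^{k_0}$ and apply Deligne's bounds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corLC}]
The constructions in the proof of Lemma \ref{lemInv} can be made over an affine open neighborhood of the image of $v$ in $Y_{\Qp}/\!/G$. So one $l$ works for all $v_1$ near $v$, and we may assume that the tuples $c$ for $v$ and $v_1$ are congruent modulo $p^n$. The operation $w\mapsto w^\natural$, taken for $v_1$ and for $v$, gives maps between the two affine Springer fibers. They are mutually inverse by Lemma \ref{lemInv} (4), and they are compatible with $F$, $h_1$ and $h_2$. They change $w$ by a multiple of $p^{3l}$, while $|\bar w|\ge|\pi|^l$ by \eqref{eqStable}. So they preserve $\varepsilon$ by Lemma \ref{lemEuler} (2).
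\end{proof}

\begin{ex}
We check the theorem on an improper intersection. In Example \ref{exIntro} (1), let $r=3$ and let $v$ be a triple of vectors with Gram matrix $p\cdot1_3$. Then $X$ is the variety of all subspaces of $\F^3$. The Frobenius exchanges dimensions $i$ and $3-i$, and $h_2$ lowers the dimension by one. So only the component of $C$ consisting of the flags $L\subset H\subset\F^3$ contributes.

Let $x_1,x_2,x_3$ be the first Chern classes of $L$, $H/L$ and $\F^3/H$. The three equations form a section of $(H/L)^3$. Their zero locus is regularly embedded of codimension two, with normal directions $p$ and $\mathrm{Hom}(\F^3/H,H/L)$. The excess line bundle has class $3x_2-(x_2-x_3)=x_2-x_1$, which is the class of the relative tangent bundle of $h_1$. Hence $T(x_1^j)=x_1^j+x_2^j$. In the bases given by the powers of the hyperplane classes $-x_1$ and $x_3$, the operator $T$ is $\mathrm{diag}(2,1,-1)$. Theorem \ref{thmMain} gives
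$$\Int(v)=2+p-p^2.$$
For odd $p$, the formula of \cite{LZ1} gives $(1+p)(1-p^2)+(p^3+1)$, which is the same number.
\end{ex}

\part{Appendix on Euler classes and local terms}

\section{Perfect rings and their untilts}

\subsection{Test points}\label{ssTest}

Let $R$ be a perfect $\F$-algebra and let $\fn$ be the radical of a finitely generated ideal $J$. Assume that $(R,\fn)$ is henselian. Then $W(R)$ is henselian along every ideal contained in $(p,W(\fn))$. So torsors under reductive groups, and sections of smooth quasi-projective schemes, lift along such ideals. All lifts of this kind in the main text are obtained in this way. To lift with prescribed values both modulo $p^n$ and on a closed subscheme, one uses the intersection of the two ideals.

A \emph{test point} is a map $R\to\cO_K$ that sends $\fn$ into the maximal ideal $\fm$, where $K$ is a complete algebraically closed non-archimedean field. It is \emph{analytic} if it does not kill $\fn$. Inequalities between norms are always meant at all test points. For $x=\sum p^i[x_i]\in W(\cO_K)$ we put
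$$\|x\|=\sup_i|x_i|,\qquad\|x\|_n=\max_{i<n}|x_i|.$$
The balls for these norms are the ideals $([\varpi])$ and $([\varpi],p^n)$. We have $\|px\|=\|x\|$ and $\|\sigma x\|=\|x\|^p$. The norm of an element of a finite projective module is the maximum of the norms of its coordinates.

Let $\pi\in\fn$ and $\xi=p-[\pi]$. Then $\cO_K^\sharp=W(\cO_K)/\xi$ is a valuation ring in which the image of $[x]$ has absolute value $|x|$. In particular $|p|=|\pi|$. The next lemma is a form of the approximation lemma of Scholze and Kedlaya--Liu \cite{KL}.

\begin{lem}\label{lemDiv}
Let $M$ be a finite projective $W(R)$-module, $x\in M$ and $j\ge0$. There is $s\in M$ with $s\equiv x\bmod\xi$ and $\|s\|\le\max(|x\bmod\xi|,|\pi|^j)$.
\end{lem}

\begin{proof}
We may assume $M=W(R)$. For $j=0$ take $s=x$. If $s=[s_0]+py$ works for $j$, then $|s_0|\le\max(|x\bmod\xi|,|\pi|\,\|y\|)$ and $\|y\|\le\|s\|$. So $[s_0]+[\pi]y$ works for $j+1$.
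\end{proof}

If $R$ is $J$-adically complete, then $R^\sharp=W(R)/\xi$ is a perfectoid ring with tilt $R$. An element of $R^\sharp$ that vanishes at all test points is zero. This follows from arc descent \cite[Proposition 8.10]{BS2} after $J$-adic completion.

\subsection{Euler classes}

Cohomology is \'etale cohomology with coefficients $\mathbb Z/\ell^i$, followed by the limit over $i$ and inversion of $\ell$. We omit Tate twists and write $H^*(R)$ for $H^*(\Spec R)$. Cohomology with supports in $V(J)$ does not change under perfection, henselization or $J$-adic completion \cite{BM}. If $R$ is complete, then \cite[Theorem 2.2.7]{CS} gives an isomorphism
\begin{equation}\label{eqTilt}
H^*_{V(J)}(R^\sharp)\cong H^*_{V(J)}(R)
\end{equation}
that is functorial in $(R,\pi)$ and is the identity for $\pi=0$. Here it is enough that $R$ is $\pi$-adically complete. A section $s$ of a vector bundle of rank $r$ has an Euler class $e(s)$ of degree $2r$, supported on its zero locus.

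\begin{lem}\label{lemEuler}
Let $R$ be $J$-adically complete.
\begin{itemize}
\item[(1)] Let $s$ be an element of a finite projective $W(R)$-module, with images $s^\sharp$ modulo $\xi$ and $s^\flat$ modulo $p$. If $|s^\flat|=\|s\|\ne0$ at all analytic test points, then \eqref{eqTilt} takes $e(s^\sharp)$ to $e(s^\flat)$.
\item[(2)] Let $s_0,s_1$ be sections of a vector bundle on $R^\sharp$. If $|s_1-s_0|<|s_0|$ at all analytic test points, then $e(s_0)=e(s_1)$ in $H^*_{V(J)}(R^\sharp)$.
\end{itemize}
\end{lem}

\begin{proof}
Every point outside $V(J)$ specializes into $V(J)$. So a section that vanishes at no analytic test point has its zeros in $V(J)$. Let $R'$ be the $J$-adic completion of $R[\tau^{1/p^\infty}]$. By homotopy invariance, the two maps $H^*_{V(J)}(R')\to H^*_{V(J)}(R)$ given by $\tau=0$ and $\tau=1$ are equal.

For (1), untilt $R'$ by means of $p-[\tau\pi]$. The image of $s$ in this untilt has absolute value $|s^\flat|$. So it has an Euler class with supports in $V(J)$, which specializes to $e(s^\flat)$ and to $e(s^\sharp)$. For (2), untilt by means of $p-[\pi]$ and use the section $s_0+[\tau](s_1-s_0)$.
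\end{proof}

\section{Local terms}\label{ssLocal}

Let $S$ be the perfection of a separated $\F$-scheme of finite type. Let $\pr:Q\to S$ be the perfection of a smooth separated morphism of relative dimension $r+a$. Let $\Sigma\subset Q$ be closed and let $\Phi:\Sigma\to S$ be a morphism. A class $\alpha\in H^{2r}_\Sigma(Q)$ is the same as a cohomological correspondence $\Phi^*\Ql\to(\pr|_\Sigma)^!\Ql[-2a]$. It has a Lefschetz--Verdier trace
$$\tr(\alpha)\in H^{BM}_{2a}(\mathrm{Fix}),\qquad\mathrm{Fix}=\{\pr=\Phi\}\subset\Sigma,$$
obtained by base change along the diagonal of $S$. We use the following properties.

\begin{itemize}
\item[(T1)] If $S$ and $\Sigma$ are proper and $a=0$, then the degree of $\tr(\alpha)$ is the alternating trace of $\pr_*(\alpha\cup\Phi^*(\cdot))$ on $H^*(S)$. This is the Lefschetz--Verdier formula, see \cite[\S1.2]{Va}.
\item[(T2)] The trace commutes with pullback along smooth maps $Q'\to Q$. This follows from its definition by base change.
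\item[(T3)] If $S$ is perfectly smooth and $\Phi$ extends to $Q$, then $\tr(\alpha)$ is the product of $\alpha$ with the pullback of the class of the diagonal, see \cite{Ol}. Changing the smooth model of $S$ rescales the class of the diagonal and the orientation of $Q$ by factors that cancel.
\item[(T4)] Let $S'\subset S$ be defined by a finitely generated ideal sheaf $\cJ$, and let $C'\subset\Sigma\cap\pr^{-1}(S')$ be closed. Assume that $|\Phi^*\cJ|\le|\pr^*\cJ|^p$ at all test points of $\Sigma$ centered on $C'$. Then, after shrinking $Q$ around $C'$, the set $\mathrm{Fix}$ lies over $S'$, and $\tr(\alpha)$ equals the trace of the restriction of $\alpha$ to $\pr^{-1}(S')$.
\end{itemize}

We explain (T4). The contraction theorem gives this conclusion, for schemes of finite type, whenever $S'$ is defined by an ideal $\cJ_1$ with
$$\Phi^*\cJ_1\subset\pr^*\cJ_1\qquad\text{and}\qquad\Phi^*\cJ_1^{\,j}\subset\pr^*\cJ_1^{\,j+1}\quad\text{for some }j.$$
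It is \cite[Theorem 2.1.3]{Va}. For correspondences with a shift, see \cite[Theorem 7.5.1]{FK}. That theorem is stated for motivic sheaves, which covers the Euler classes to which we apply it.

To verify the hypothesis, choose models of finite type. By the valuative criterion, $\Phi^*\cJ$ is integral over $\pr^*\cJ^2$ near $C'$. So there is a constant $e$ with $\Phi^*\cJ^N\subset\pr^*\cJ^{2N-e}$ for all large $N$. Then $\cJ_1=\cJ^N$ satisfies both conditions for large $N$.

\end{document}
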